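\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\newtheorem{defns}[thm]{Definitions}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{facts}[thm]{Facts}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\si}{\sigma}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Aut}{{\rm Aut}}

\title{Commuting correspondences and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
An algebraic relation between two generic solutions of a difference equation is a correspondence commuting with the equation. We study commuting pairs of polarized correspondences on complex projective varieties of arbitrary dimension. If no non-trivial word in the two correspondences fixes a non-constant function, we show that both become \'etale on a suitable smooth model. Nothing is assumed about their degrees or ramification, and a version of the result allows them to move the base field. If in addition the pair preserves no fibration, has no totally invariant subvariety, and does not reduce to a pair of automorphisms, then the model is an abelian variety or a compact Shimura variety. The proof uses coordinates which are cumulative for both correspondences at once, and a measure on the space of inertia elements.
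\end{abstract}

\section*{Introduction}

The trichotomy for difference fields (\cite{CH}, \cite{CHP}, \cite{CHv}) sorts minimal difference equations into those governed by a fixed field, those governed by a commutative algebraic group, and the disintegrated ones. Of the last class it tells us that all algebraic relations among solutions come from relations between pairs. It does not tell us which relations occur. Geometrically, an equation is a correspondence $\si$ on a variety, and a relation between two generic solutions is a second correspondence $\tau$, commuting with the first. One is thus led to ask when two correspondences can commute.

For single-valued maps the question has a long history. Ritt \cite{R} proved that commuting rational functions of degree at least $2$ have a common iterate or come from an algebraic group, and Eremenko \cite{E} recast this in terms of orbifolds. Dinh and Sibony \cite{DS} treated endomorphisms of ${\mathbb P}^d$ of multiplicatively independent degrees, and Kaufmann \cite{Ka} the remaining case on ${\mathbb P}^2$. Ji, Song and Xie \cite{JSX} recently extended the theorem of Dinh and Sibony to polarized endomorphisms of normal projective varieties. For one-variable maps, including maps twisted by a field automorphism, see also \cite{MS}, \cite{P} and \cite{NZ}.

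A difference equation is in general multivalued, and then there is a further source of examples: the Hecke correspondences on Shimura varieties. Modular correspondences were put forward in this connection by Veselov \cite{V}; see also \cite{Z}. The method of Eremenko and Dinh--Sibony starts at a repelling periodic point, and cannot detect Hecke correspondences, which are local isometries. On the other hand, theorems of Margulis \cite{M}, Nadel \cite{N} and Frankel \cite{F} allow one to recognize a Shimura variety from its {\em \'etale} correspondences. What is needed is a passage from commutation to \'etaleness.

We provide this passage in every dimension, for correspondences which multiply an ample class by a scalar. Suppose that $\si$ and $\tau$ are two such, that they commute, and that no $\si^i\tau^j$ with $(i,j)\neq(0,0)$ fixes a non-constant function. Theorem \ref{etale} says that {\em there is a smooth model on which both are finite \'etale correspondences.} Theorem \ref{class} identifies the model when the pair preserves no fibration, has no totally invariant subvariety, and does not come from automorphisms: {\em it is an abelian variety or a compact Shimura variety.} Thus arithmetic quotients of bounded symmetric domains emerge from a commutation relation, with no hypothesis on curvature, fundamental group or ramification. The hypothesis on invariant functions plays the part of the absence of rank one factors in the rigidity theory of $\Z^2$-actions.

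Our starting point is the notion of a {\em cumulative} equation, which Chatzidakis and Hrushovski introduce in \cite{CHv} with the expectation that it will have other uses. It asks that $\si(a)$ be rational over $a$ and $\si^m(a)$, for all $m\geq1$. Such coordinates are constructed in \cite{CHld}, where the link with Willis's tidy subgroups is also explained. Willis's theory gives coordinates which are cumulative for $\si$ and $\tau$ simultaneously. In these coordinates, the set of $(i,j)$ such that a given inertia element fixes $\si^i\tau^j(a)$ is a convex polygon, with sides in finitely many rational directions. A long side forces a long orbit to remain in the branch locus, and this is exponentially unlikely. Summing over polygons shows that the total ramification is finite.

Several devices along the way are borrowed. Complete sets come from Bella\"\i che \cite{B}, and the use of the Perron--Frobenius theorem on the graph of a correspondence from Hallouin and Perret \cite{HP}. Lemma \ref{complete} is a form of Mautner's lemma, and Proposition \ref{finite} uses the mass transport principle. The passage to the isometry group of the universal cover follows \cite{N} and \cite{F}.

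We work in characteristic $0$, and always assume a polarization. The \'etale model exists whether or not there are totally invariant subvarieties, but we classify it only when there are none. In particular, we do not obtain a characterization of non-compact Shimura varieties.

\medskip\noindent
{\bf Plan of the paper}. Section 1 contains the definitions. Cumulative coordinates are set up in section 2. Section 3 proves the existence of the \'etale model. Section 4 contains the classification, and its consequence for minimal difference equations.

\section{Setting, notation, basic definitions}

\begin{para}{\bf Setting and notation}.
We fix a normal projective complex variety $X$ of dimension $d\geq1$, an ample rational class $H$ on $X$, and an algebraic closure $K$ of $\C(X)$. Numerical equivalence is written $\equiv$. A {\em function field} is a subfield of $K$ which is finitely generated of transcendence degree $d$ over $\C$. For $\C(X)\subseteq E\subseteq K$, we let $X_E$ be the normalization of $X$ in $E$. It is a variety if $E$ is a function field, and a limit of varieties in general. Pull-backs of $H$ are again denoted by $H$.

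\smallskip\noindent
{\bf Conventions}. All automorphisms map $\C$ onto itself. Those which fix $\C$ pointwise are called {\em linear}. An automorphism $g$ of $K$ carries a model $Y$ of a function field $E$ to a model $gY$ of $g(E)$, and likewise for subvarieties and divisor classes. If $g$ is linear, $gY$ is a copy of $Y$. For $Y$ projective, $Z_g(Y)$ is the normal variety with function field $E\cdot g(E)$ which is finite over $Y\times gY$, and $\pi_1,\pi_2$ are its projections. This is the correspondence, or difference equation, defined by $g$ on $Y$.
\end{para}

\begin{defns}\label{defs}\ 
\begin{enumerate}
\item An automorphism $g$ of $K$ is {\em polarized} if $\pi_2^*(gH)\equiv\lambda(g)\pi_1^*H$ on $Z_g(X)$, for some $\lambda(g)>0$. This depends only on the restriction of $g$ to $\C(X)$.
\item Let $Y$ be a smooth model of a function field $E$. We say that $g$ is {\em \'etale on $Y$} if some model of $E\cdot g(E)$ is finite \'etale over both $Y$ and $gY$.
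\item A {\em system} is a field $L$, with $\C(X)\subseteq L\subseteq K$, together with an action of $A=\Z^2$ on $L$ by polarized automorphisms. We write $A$ additively. The group of all extensions of these automorphisms to $K$ is denoted by $\tilde A$.
\item Let $E$ be a function field with $\C(X)\subseteq E\subseteq L$, and $w\in A$. A closed subset of $X_E$ is {\em $w$-invariant} if its inverse image in $X_L$ is mapped onto itself by $w$. An {\em exceptional set} is a non-empty proper closed subset of some such $X_E$ which is $w$-invariant for all $w\in A$.
\item The system has {\em higher rank} if, for each $w\neq0$ with $\lambda(w)=1$, each such $X_E$ has only finitely many $w$-invariant hypersurfaces.
\item The system is {\em primitive} if every $A$-stable field between $\C$ and $L$ has transcendence degree $0$ or $d$ over $\C$. It is {\em bounded} if $L$ contains an $A$-stable function field.
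\end{enumerate}
\end{defns}

\begin{rems}\label{rems}\ 
\begin{enumerate}
\item If $g$ is polarized, then $\pi_1^*H$ and $\pi_2^*(gH)$ are both proportional to their sum, which is ample. So $\pi_1$ and $\pi_2$ are finite. Hence $g$ is polarized exactly when it acts on $X_K$ and multiplies $H$ by a scalar. The polarized automorphisms therefore form a group $P$, on which $\lambda$ is a homomorphism.

\item The linear elements of $P$ form a normal subgroup $G$. With the topology of pointwise convergence, $G$ is totally disconnected and locally compact, and $\Gal(K/\C(X))$ is a compact open subgroup. For a subgroup $V$ of $G$ and $g\in P$, we write $gV$ for the conjugate $gVg^{-1}$.

Let $V$ be compact open. It has an open normal subgroup $V'$ fixing $\C(X)$. The quotient of $X_{K^{V'}}$ by $V/V'$ is a normal projective model of the fixed field $K^V$, which we call $X_V$. As $\lambda(V)=1$, the class $H$ descends to an ample class on $X_V$. We have $X_{gV}=gX_V$.

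\item Higher rank is automatic if $\lambda$ is injective on $A$. If $A$ acts linearly, {\em it holds as soon as no $w\neq0$ fixes an element of $L\setminus\C$.} Indeed, by \cite[Theorem 1.1]{BMT}, if $\pi_1,\pi_2:Z\to X_E$ are finite surjective morphisms of complex varieties and $\pi_1^{-1}(D)=\pi_2^{-1}(D)$ for infinitely many hypersurfaces $D$, then $\varphi\circ\pi_1=\varphi\circ\pi_2$ for some non-constant rational function $\varphi$.

Some hypothesis of this kind is needed. For any correspondences $f,g$ on ${\mathbb P}^1$, each having two equal degrees, $(f,{\rm id})$ and $({\rm id},g)$ are polarized and commute.

\item Two commuting polarized endomorphisms $f,g$ of $(X,H)$ give a system, with $L$ the direct limit of $\C(X)$ under $(fg)^*$. So do two commuting Hecke operators on the tower over a compact Shimura variety; here $H$ is the canonical class and $\lambda=1$.

More generally, take two polarized correspondences whose two composites are isomorphic over $X\times X$, and assume that the iterates of the composite are irreducible. A generic two-sided path using them alternately extends, by completing squares, to a grid of points indexed by $\Z^2$. The field generated by this grid and its edges is a system.

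\item If a subfield $K'$ of $K$ is $\tilde A$-stable, it is stable under $\Gal(K/L)$, and so is algebraic over $K'\cap L$. Primitivity and boundedness may therefore be tested on $\tilde A$-stable subfields of $K$.
\end{enumerate}
\end{rems}

\section{Cumulative coordinates for two operators}

{\bf Assumptions}. Until the end of section 3, we fix a system of higher rank. In particular $A$ acts faithfully, and $\tilde A/\Gal(K/L)\simeq A$.

\begin{facts}\label{willis}
Let $\alpha$ be an automorphism of a totally disconnected locally compact group $G$. Its {\em scale} $s(\alpha)$ is the least value of $[\alpha V:\alpha V\cap V]$, for $V$ a compact open subgroup. The subgroups attaining this value are {\em tidy} for $\alpha$.
\begin{enumerate}
\item (\cite{W1}, \cite{W2}) A subgroup $V$ tidy for $\alpha$ is tidy for all $\alpha^n$, $n\in\Z$, and $s(\alpha^n)=s(\alpha)^n$ for $n\geq0$. Moreover $V=V_+V_-$, where $V_\pm=\bigcap_{n\geq0}\alpha^{\pm n}V$. The intersection of two subgroups tidy for $\alpha$ is tidy for $\alpha$.
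\item (\cite[\S4]{SW}) Let $\mathcal H$ be a group of automorphisms of $G$. Assume that the conjugations by the elements of some compact subgroup of $G$ form a normal subgroup of $\mathcal H$, with finitely generated abelian quotient. Then some $V$ is tidy for every element of $\mathcal H$.
\item (\cite[\S6]{W3}) Any $V$ as in (2) is a product, in some order, of closed subgroups $R_0,\ldots,R_q$ with the following properties. There are non-zero homomorphisms $\rho_1,\ldots,\rho_q:{\mathcal H}\to\Z$ and integers $s_j>1$ such that, for all $\alpha\in\mathcal H$:
$$\alpha R_0=R_0,\qquad \alpha R_j\supseteq R_j\ \hbox{ if }\rho_j(\alpha)\geq0,\qquad s(\alpha)=\prod_j s_j^{\max(\rho_j(\alpha),0)}.$$
\end{enumerate}
\end{facts}

\begin{para}{\bf The choice of coordinates}.
We apply this to $\tilde A$, acting on $G$ by conjugation. The elements of $\Gal(K/L)$ have scale $1$. So they normalize every subgroup $V$ tidy for $\tilde A$, and are killed by the $\rho_j$. Replacing $V$ by $V\cdot\Gal(K/L)$ does not increase the indices $[\alpha V:\alpha V\cap V]$. We may thus fix {\em a subgroup $U$, tidy for $\tilde A$ and containing $\Gal(K/L)$}, together with its factors $R_j$ and the homomorphisms $\rho_j:A\to\Z$.

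For $a\in A$, let $U_a$ be the conjugate of $U$ by a lift of $a$. We use the same letter for an element of $A$ and a lift of it whenever the choice is immaterial. Let $\Phi$ be the finite set of surjective homomorphisms $A\to\Z$ which are proportional to some $\rho_j$. Note that $\Phi=-\Phi$.
\end{para}

\begin{lem}\label{hull}
Let $F\subseteq A$ be non-empty, and let $c\in A$ satisfy $\rho(c)\leq\sup_F\rho$ for all $\rho\in\Phi$. Then $\bigcap_{f\in F}U_f\subseteq U_c$.
\end{lem}

\begin{proof}
We may assume that $F$ is finite. Then $V=\bigcap_{f\in F}U_f$ is tidy for $\tilde A$, and has its own factors $R'_i$ and homomorphisms $\rho'_i$. By \ref{willis}(3), $\log s$ extends to a convex piecewise linear function on $A\otimes{\mathbb R}$, which fails to be locally linear exactly on the lines $\ker\rho'_i$. The same is true of the lines $\ker\rho_j$. Hence each $-\rho'_i$ is a positive multiple of an element of $\Phi$.

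For each $i\geq1$ there is therefore $f\in F$ with $\rho'_i(c-f)\geq0$. Conjugation by $c-f$ maps $U_f$ onto $U_c$, and maps $R'_i\subseteq U_f$ onto a group containing $R'_i$. So $R'_i\subseteq U_c$. The same argument, with any $f$, applies to $R'_0$.
\end{proof}

Put $E=K^U$, and take $F=\{0,ma\}$ and $c=a$. The lemma gives $a(E)\subseteq E\cdot a^m(E)$ for every $m\geq 1$. Thus generators of $E$ are cumulative, in the sense of \cite{CHv}, for all $a\in A$ at once.

\begin{lem}\label{markov}
Let $w\in A$ and $W_n=U_0\cap U_w\cap\cdots\cap U_{nw}$. Then $W_n$ acts transitively on the cosets of $U_{nw}\cap U_{(n+1)w}$ in $U_{nw}$.
\end{lem}

\begin{proof}
The number of these cosets is $s=s(-w)$. Each index $[W_i:W_{i+1}]$ is at most $s$. Their product over $0\leq i\leq n$ is at least $[U:U\cap U_{(n+1)w}]=s^{n+1}$. So they all equal $s$.
\end{proof}

\begin{para}{\bf Complete sets}.
Let $\V$ be the set of valuation rings of $K$ lying over prime divisors of $X$. The group $P$ acts on $\V$. For $V$ compact open, we identify the prime divisors of $X_V$ with the $V$-orbits in $\V$.

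Let $w\in A$. A finite set of $U$-orbits is {\em $w$-complete} if its union is $w$-invariant. Let $C_w\subseteq\V$ be the union of all the orbits belonging to $w$-complete sets.
\end{para}

\begin{lem}\label{complete}
The set $C_w$ is $\tilde A$-invariant. If $w\neq0$ and $\lambda(w)=1$, it is a finite union of $U$-orbits.
\end{lem}

\begin{proof}
The second assertion is the hypothesis of higher rank, applied to the field $K^U\cdot\C(X)\subseteq L$.

For the first, let $C$ be the union of a $w$-complete set, and $g\in\tilde A$. Since $g$ and $w$ commute modulo $\Gal(K/L)\subseteq U$, the set $gC$ is $w$-invariant. The group $M=\bigcap_{n\in\Z}U_{nw}$ is normalized by $w$, so $C'=M\cdot gC$ is $w$-invariant too. It is a finite union of orbits of any open normal subgroup of $U$ contained in $gU$.

The stabilizer $S$ of $C'$ in $G$ is thus open, contains $M$, and is normalized by $w$. Let $U_\pm$ be as in \ref{willis}(1), for $w$. The compact groups $w^{-n}U_+$ decrease to $M$, so they lie in $S$ for large $n$. Hence $U_+\subseteq S$, and similarly $U_-\subseteq S$. So $U\subseteq S$, and $gC\subseteq C'\subseteq C_w$.
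\end{proof}

\section{Existence of \'etale models}

\begin{para}{\bf Inertia elements}.
For $v\in\V$, let $I_v$ be the group of elements of $G$ which preserve $v$ and act trivially on its residue field. For a subgroup $V$ of $G$, put
$$\Sigma_V=\{(v,\gamma)\mid v\in\V,\ \gamma\in I_v\cap V\}.$$
The group $P$ acts by $g(v,\gamma)=(gv,g\gamma g^{-1})$, and $g\Sigma_V=\Sigma_{gV}$.

Fix a left Haar measure $\mu$ on $G$. Let $V$ be compact open and $x$ a prime divisor of $X_V$. Choose $v$ in the orbit $x$ according to the $V$-invariant probability measure, and then $\gamma$ according to the Haar probability measure of $I_v\cap V$. Multiply the resulting probability measure by
$$m_x=\mu(V)\,(H^{d-1}\cdot x).$$
Summing over all $x$ gives a measure $m$ on $\Sigma_V$. For fixed $V$, the numbers $m_x$ are bounded below by a positive constant, since $H$ is ample.
\end{para}

\begin{lem}\label{measure}
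Let $V'\subseteq V$ be compact open subgroups of $G$.
\begin{enumerate}
\item The measure on $\Sigma_{V'}$ is the restriction of the measure on $\Sigma_V$.
\item The set $\Sigma_V\setminus\Sigma_{V'}$ lies over finitely many prime divisors of $X_V$, and so has finite measure.
\item Each $g\in P$ multiplies $m$ by $\lambda(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $z$ be a prime divisor of $X_{V'}$ over $x$, with ramification index $e$ and residue degree $f$. A random $v\in x$ lies in $z$ with probability $ef/[V:V']$. Given this, $\gamma$ lies in $V'$ with probability $1/e$. The conditional distribution is the one used to define the measure on $\Sigma_{V'}$. The total masses agree because $H^{d-1}\cdot z=f\,(H^{d-1}\cdot x)$.

(2) The set lies over the branch divisors of $X_{V'}\to X_V$.

(3) The product of $\mu(V)$ and the top self-intersection of $H$ on $X_V$ does not depend on $V$. Since $gH\equiv\lambda(g)H$, this gives $\mu(gV)=\lambda(g)^d\mu(V)$. Also $H^{d-1}\cdot gx=\lambda(g)^{1-d}(H^{d-1}\cdot x)$. So $m_{gx}=\lambda(g)m_x$.
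\end{proof}

\begin{lem}\label{decay}
Let $w\in A$ with $\lambda(w)=1$, and let $S$ be a finite set of $U$-orbits, none of them contained in $C_w$. Let $B_n$ be the set of $(v,\gamma)$ such that, for $0\leq i\leq n$, we have $\gamma\in I_v\cap U_{iw}$ and $w^{-i}v$ lies in an orbit from $S$. Then $m(B_n)=O(\theta^n)$ for some $\theta<1$.
\end{lem}

\begin{proof}
Let $Z$ be the set of orbits of $U\cap U_w$ on $\V$. For $z\in Z$, let $z^-$ be the $U$-orbit containing $z$, and $z^+$ the $U$-orbit containing $w^{-1}z$. Let $p(z)$ be the proportion of $z^-$ occupied by $z$, and $q(z)$ the proportion of the $U_w$-orbit $wz^+$ occupied by $z$. These numbers are positive, and for each $U$-orbit $x$,
$$\sum_{z^-=x}p(z)=\sum_{z^+=x}q(z)=1.$$

To $v\in\V$ attach its itinerary $z_1,\ldots,z_n$, where $w^{-(i-1)}v\in z_i$. Thus $z_i^+=z_{i+1}^-$. The first $i$ terms are unchanged when $v$ is moved by the group $W_i$ of Lemma \ref{markov}. By that lemma, when $v$ is moved by a random element of $W_i$, the next term takes each value $z$ with $z^-=z_i^+$ with probability $p(z)$.

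The part of $B_n$ with a given itinerary, leading from $x$ to $x'$, therefore has measure at most $m_x\prod p(z_i)$. We may also compute in $\Sigma_{U_{nw}}$, reading the itinerary backwards. As $w$ preserves $m$, this gives the bound $m_{x'}\prod q(z_i)$. Taking the geometric mean,
$$m(B_n)\leq\max_{x\in S}m_x\cdot\sum_{x,x'\in S}Q^n(x,x'),\qquad Q(x,x')=\sum_{z^-=x,\ z^+=x'}\sqrt{p(z)q(z)},$$
where $Q$ is a matrix indexed by $S\times S$.

It remains to show that $Q$ has spectral radius less than $1$. Otherwise, the Perron--Frobenius theorem gives a non-zero function $f\geq0$ on $S$ with $Qf\geq f$. Extend $f$ by $0$ to all $U$-orbits. Then
$$\|f\|^2\leq\sum_z\sqrt{p(z)q(z)}\,f(z^-)f(z^+)\leq\tfrac12\sum_z\bigl(p(z)f(z^-)^2+q(z)f(z^+)^2\bigr)=\|f\|^2.$$
Equality forces $p(z)f(z^-)^2=q(z)f(z^+)^2$ for every $z\in Z$. So the support of $f$ is a non-empty $w$-complete subset of $S$, a contradiction.
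\end{proof}

\begin{para}{\bf Polygons and their sides}.
For each $\rho\in\Phi$, choose a generator $w_\rho$ of $\ker\rho$, and $e_\rho\in A$ with $\rho(e_\rho)=1$. Let $C$ be the union of the $C_{w_\rho}$ for which $\lambda(w_\rho)=1$. By Lemma \ref{complete}, $C$ is a finite union of $U$-orbits, and is invariant under
$$\Gamma=\langle U,\tilde A\rangle.$$
We write $\Sigma^\circ_V$ for the part of $\Sigma_V$ lying over $\V\setminus C$.

For $\xi=(v,\gamma)\in\Sigma^\circ_G$, put $F_\xi=\{a\in A\mid\gamma\in U_a\}$. Then $F_{a\xi}=a+F_\xi$. By Lemma \ref{hull}, a non-empty $F_\xi$ is a polygon:
$$F_\xi=\{c\in A\mid\rho(c)\leq h_\rho\hbox{ for all }\rho\in\Phi\},\qquad h_\rho=\sup_{F_\xi}\rho\in\Z\cup\{\infty\}.$$
We call it a {\em strip} if $F_\xi\neq A$ and the $\rho$ with $h_\rho<\infty$ are all equal up to sign. Half-planes count as strips. Finally, let
\begin{align*}
D_{\rho,n}&=\{\xi\in\Sigma^\circ_U\mid iw_\rho\in F_\xi\hbox{ and }iw_\rho+e_\rho\notin F_\xi\hbox{ for }0\leq i\leq n\},\\
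\Sigma_\infty&=\{\xi\in\Sigma^\circ_U\mid F_\xi=A\}.
\end{align*}
\end{para}

\begin{lem}\label{sides}\ 
\begin{enumerate}
\item If $\lambda(w_\rho)=1$, then $m(D_{\rho,n})$ decays exponentially with $n$.
\item The set of $\xi\in\Sigma^\circ_U$ for which $F_\xi$ is a strip is null.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\xi\in D_{\rho,n}$, then $w_\rho^{-i}\xi\in\Sigma^\circ_U\setminus\Sigma_{U_{e_\rho}}$ for $0\leq i\leq n$. By \ref{measure}(2), this last set lies over a finite set of $U$-orbits outside $C$. Apply Lemma \ref{decay}.

(2) Let $D_\rho$ be defined like $D_{\rho,n}$, but with $i$ ranging over $\Z$. It is $w_\rho$-invariant and has finite measure. If $\lambda(w_\rho)\neq1$, it is null by \ref{measure}(3). If $\lambda(w_\rho)=1$, it is null by (1). Every $\xi$ whose polygon is a strip lies in one of the countably many $A$-translates of the sets $D_\rho$.
\end{proof}

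Let $N=\bigcap_{g\in\Gamma}gU$. It is a compact normal subgroup of $\Gamma$. So $K^N$ is a $\Gamma$-stable Galois extension of $K^U$, with group $U/N$.

\begin{prop}\label{invariance}
The sets $\Sigma_\infty$ and $\Sigma^\circ_N$ differ by a null set.
\end{prop}

\begin{proof}
Fix $j\geq1$, let $w$ generate $\ker\rho_j$, and put $M=\bigcap_{n\in\Z}U_{nw}$. The factor $R_j$ of $U$ is normalized by $w$, so $R_j\subseteq M$. Hence $R_j$ preserves $\Sigma^\circ_M$.

If $\xi\in\Sigma^\circ_M$, then $F_\xi$ contains $\Z w$, so it is either $A$ or a strip. By \ref{sides}(2), $\Sigma^\circ_M$ and $\Sigma_\infty$ differ by a null set. Thus each element of $R_j$ preserves $\Sigma_\infty$ up to a null set.

The factor $R_0$ lies in every $U_a$, and so preserves $\Sigma_\infty$. So does $\tilde A$. It follows that every $g\in\Gamma$ preserves $\Sigma_\infty$ up to a null set, and therefore almost all of $\Sigma_\infty$ lies in $\Sigma_{gU}$. There are only countably many groups $gU$ with $g\in\Gamma$, because $\Gamma$ is finitely generated over $U$ and commensurates it. So almost all of $\Sigma_\infty$ lies in $\Sigma_N$. The inclusion $\Sigma^\circ_N\subseteq\Sigma_\infty$ is clear.
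\end{proof}

\begin{prop}\label{finite}
The set $\Sigma^\circ_U\setminus\Sigma_\infty$ has finite measure.
\end{prop}

\begin{proof}
{\bf Case 1}: $\lambda(a)<1$ for some $a\in A$.

For $c\in A$, let $\psi(c)$ be the measure of the symmetric difference of $\Sigma_U$ and $\Sigma_{U_c}$. It is finite by \ref{measure}(2). Going from $0$ to $c$ through $a$ and $a+c$, and using \ref{measure}(3), we find
$$\psi(c)\leq\psi(a)+\lambda(a)\psi(c)+\lambda(c)\psi(a).$$
So $\psi$ is bounded on the set where $\lambda\leq2$. As $A$ has rank $2$, there are infinitely many distinct $c_n\in A$ with $1/2\leq\lambda(c_n)\leq2$.

By Fatou's lemma, for all $\xi\in\Sigma^\circ_U$ outside a set of finite measure, $F_\xi$ contains both $c_n$ and $-c_n$ for infinitely many $n$. If $h_\rho<\infty$, then $|\rho(c_n)|$ is bounded along these $n$. This cannot happen for two independent $\rho$. So $F_\xi$ is $A$ or a strip, and we conclude by \ref{sides}(2).

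\smallskip\noindent
{\bf Case 2}: $\lambda=1$ on $A$.

Now $A$ preserves $m$. Fix a Euclidean norm on $A\otimes{\mathbb R}$. For $\xi\in\Sigma^\circ_U\setminus\Sigma_\infty$, let
$$r=r(\xi)=\min_{\rho\in\Phi}h_\rho/|\rho|,$$
and choose $\rho$ attaining the minimum. The real polygon defined by the inequalities $\rho'\leq h_{\rho'}$ contains the disc of radius $r$ about $0$. The line $\rho=h_\rho$ touches this disc at a point $y$.

Let $\beta>0$ be a lower bound for the angles between distinct elements of $\Phi$. If $\rho'\neq\pm\rho$ makes an angle $\beta'$ with $\rho$, and $y'$ is on the tangent line at distance $t$ from $y$, then
$$\rho'(y')/|\rho'|\leq r\cos\beta'+t\sin\beta'.$$
This is at most $r$ when $t\leq r\tan(\beta'/2)$. Hence the real polygon contains the segment of the tangent line with centre $y$ and half-length $r\tan(\beta/2)$, where we take $\beta\leq\pi/2$.

The points of $A$ on this line are spaced by $w_\rho$. Adding $e_\rho$ to any of them gives a point outside $F_\xi$. So there are constants $\epsilon,n_0>0$ such that, whenever $n\geq n_0$ and $n\leq r(\xi)<n+1$, we have
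$$\xi\in bD_{\rho,\lfloor\epsilon n\rfloor}\quad\hbox{for some }\rho\in\Phi\hbox{ and some }b\in A\hbox{ with }|b|\leq2(n+1).$$
By \ref{sides}(1), the set of these $\xi$ has measure $O(n^2\theta^n)$ for some $\theta<1$. This is summable over $n$.

If $r(\xi)<n_0$, then $F_\xi$ omits $(h_\rho+1)e_\rho$, which belongs to a fixed finite subset of $A$. These $\xi$ form a set of finite measure by \ref{measure}(2).
\end{proof}

\begin{thm}\label{etale}
For any system of higher rank, there is a smooth variety $Y$, with $\C(Y)$ a function field in $K$, on which every element of $\tilde A$ is \'etale. It is an open subset of a projective variety having a finite cover in common with $X$. If the system has no exceptional set, then $Y$ is projective.
\end{thm}

\begin{proof}
We will show that every element of $\Gamma$ is \'etale on $Y$.

Since $C$ is a finite union of $U$-orbits, Propositions \ref{invariance} and \ref{finite} give $m(\Sigma_U\setminus\Sigma_N)<\infty$. Let $x$ be a prime divisor of $X_U$, and let $e_x\leq\infty$ be the order of an inertia group of $K^N/K^U$ above $x$. The part of $\Sigma_U\setminus\Sigma_N$ over $x$ has measure $m_x(1-1/e_x)$. The $m_x$ are bounded below, so $e_x=1$ for all but finitely many $x$. By purity of the branch locus, the normalization $\hat X$ of $X_U$ in $K^N$ is pro-\'etale over a smooth dense open subset $X^\circ$ of $X_U$.

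The group $\Gamma$ acts on $\hat X$. For a closed point $y$ of $\hat X$, let $J_y$ be its stabilizer in $U/N$. Up to conjugacy, $J_y$ is the closure of the image of the local fundamental group of $X^\circ$ at the point of $X_U$ below $y$. Choose a Whitney stratification of $X_U$, by connected smooth subvarieties, in which $X^\circ$ is a union of strata. By topological local triviality, the conjugacy class of $J_y$ is constant over each stratum. Also, the local fundamental group at a point receives those at all nearby points.

So the $J_y$ fall into finitely many conjugacy classes, and the points of $X_U$ over which $J_y$ is infinite form a proper Zariski closed subset $B$. The inverse image of $B$ in $\hat X$ is $\Gamma$-invariant, since $\Gamma$ normalizes $N$ and commensurates $U$.

Choose an open normal subgroup $U'\supseteq N$ of $U$ such that $U'/N$ meets each finite $J_y$ trivially. Let $Y_0$ be the complement in $X_{U'}$ of the inverse image of $B$. The inverse image of $Y_0$ in $\hat X$ is $\Gamma$-invariant, and $U'/N$ acts freely on it. It is therefore pro-\'etale over $Y_0$, and also over $gY_0$ for every $g\in\Gamma$. Its quotient by $(U'\cap gU')/N$ is finite \'etale over both $Y_0$ and $gY_0$. The two inverse images of the singular loci coincide, so we may take for $Y$ the smooth locus of $Y_0$.

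The inverse image of $X_{U'}\setminus Y$ in $X_K$ is $\Gamma$-invariant. It thus comes from a closed subset of $X_U$, and $K^U\subseteq L$. If non-empty, it gives an exceptional set.
\end{proof}

\section{Using the \'etale model to get the classification}

We write $\KK_Y$ for the canonical class of $Y$, and $q(Y)$ for its irregularity. By a {\em compact Shimura variety} we mean a smooth compact quotient of a bounded symmetric domain by an arithmetic lattice.

\begin{facts}\label{geom}
Let $Y$ be a smooth complex projective variety, and $H$ an ample rational class on it.
\begin{enumerate}
\item (\cite[Theorems 3.3 and 3.5]{KM}) If $\KK_Y$ is not nef, the least $t$ such that $\KK_Y+tH$ is nef is rational, and this class is semi-ample. If $\KK_Y$ is nef and big, it is semi-ample. If $-\KK_Y$ is ample, then $Y$ is simply connected (Campana; Koll\'ar--Miyaoka--Mori).

\item (Campana \cite[\S\S5, 7]{Ca}) The variety $Y$ has a canonical rational fibration, its {\em core}, which is defined algebraically and is compatible with finite \'etale covers up to generically finite maps. The base has dimension $\dim Y$ only if $Y$ is of general type. If the base is a point, $Y$ is called {\em special}. In that case its finite \'etale covers are special, its Albanese map is surjective with connected fibres, and every complex linear representation of $\pi_1(Y)$ has virtually abelian image.

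\item Assume that $\KK_Y$ is nef. For small $\epsilon>0$, the class $\KK_Y+\epsilon H$ contains a K\"ahler metric of constant scalar curvature, or {\em cscK metric} \cite{SD}. Two cscK metrics in the same class differ by an element of $\Aut^0(Y)$ \cite{BB}. As $Y$ is not uniruled, its non-zero holomorphic vector fields have no zeroes. By the Matsushima--Lichnerowicz theorem they are then parallel for any cscK metric. Hence a class contains at most one cscK metric, and $\Aut^0(Y)\neq1$ implies $q(Y)>0$.

\item (Frankel \cite{F}, building on \cite{N}) If $\KK_Y$ is ample, some finite \'etale cover of $Y$ is a product $M_0\times M_1\times\cdots\times M_r$, where the universal cover of $M_0$ has discrete automorphism group, and $M_1,\ldots,M_r$ are quotients of bounded symmetric domains by irreducible lattices.

\item (Margulis \cite[Ch.~IX]{M}) The commensurator of a non-arithmetic irreducible lattice in the automorphism group of a bounded symmetric domain is discrete.
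\end{enumerate}
\end{facts}

\begin{thm}\label{class}
Consider a primitive system of higher rank, which is not bounded and has no exceptional set. Then every element of $\tilde A$ is \'etale on a variety $Y$ which is an abelian variety or a compact Shimura variety.
\end{thm}

In the first case the correspondences are cosets of abelian subvarieties of $Y\times gY$. In the second case, the linear ones are Hecke correspondences.

\begin{proof}
Take $Y$ and $\Gamma$ from the proof of Theorem \ref{etale}, so that $Y$ is smooth and projective. The maximal \'etale extension of $\C(Y)$ in $K$ is $\Gamma$-stable. So $\Gamma$ is also \'etale on every finite \'etale cover of $Y$, and it suffices to identify one such cover.

We will use the following principle. Suppose that a fibration of $Y$ is given by an algebraic construction compatible with finite \'etale covers. Comparing the two pull-backs to $Z_g(Y)$ shows that the algebraic closure in $K$ of the function field of its base is $\Gamma$-stable. By primitivity, the base has dimension $0$ or $d$. Likewise, a proper closed subset given by such a construction has a $\Gamma$-invariant inverse image in $X_K$. It is empty, since there is no exceptional set.

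Let $\Gamma_1$ be the subgroup generated by the conjugates $gU$, $g\in\Gamma$. It is open in $G$ and normal in $\Gamma$, and $\lambda=1$ on it. Its fixed field is $\Gamma$-stable and contained in $K^U$. As the system is primitive and not bounded,
\begin{equation}\label{fixed}
K^{\Gamma_1}=\C.
\end{equation}
In particular $\Gamma_1$ is not compact. It is therefore an infinite union of double cosets of $\Gal(K/\C(Y))$, and the varieties $Z_g(Y)$, $g\in\Gamma_1$, have infinitely many distinct images in $Y\times Y$.

\smallskip\noindent
{\bf Step 1}. {\em $\KK_Y$ is nef.}

Otherwise, let $t>0$ be as in \ref{geom}(1). This number is unchanged by finite \'etale covers and by transport of structure. Computing it on $Z_g(Y)$ for $H$ and for $gH\equiv\lambda(g)H$ shows that $\lambda(g)=1$ for all $g\in\Gamma$. So the principle applies to the contraction defined by $\KK_Y+tH$.

If the contraction is birational, its exceptional locus must be empty. But $\KK_Y+tH$ is not ample, so this is impossible. If it is constant, then $-\KK_Y$ is ample and $Y$ is simply connected. Then $\C(Y)$ is $\Gamma$-stable, and the system is bounded. This proves Step 1.

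\smallskip
Applying the principle to the core, we find that $Y$ is special or of general type.

\smallskip\noindent
{\bf Step 2}. {\em If $Y$ is special, it has a finite \'etale cover which is an abelian variety.}

Let $\omega$ be a cscK metric in a class $\KK_Y+\epsilon H$. For $g\in\Gamma_1$, the metrics $\pi_1^*\omega$ and $\pi_2^*\omega$ on $Z_g(Y)$ are cscK and lie in the same class. By \ref{geom}(3) they are equal. So each $Z_g(Y)$ comes from a holomorphic isometry of the universal cover $\tilde Y$.

It follows that $\pi=\pi_1(Y)$ has infinite index in the Lie group $\mathcal G$ of holomorphic isometries of $\tilde Y$. This group acts properly and $Y$ is compact, so $\mathcal G$ is not discrete.

Consider the adjoint representation of $\pi$ on the Lie algebra of $\mathcal G$. Its image is virtually abelian, by \ref{geom}(2). If the image is infinite, some finite \'etale cover of $Y$ has positive first Betti number. If it is finite, the kernel centralizes ${\mathcal G}^0$, which therefore acts non-trivially on the corresponding cover of $Y$, and \ref{geom}(3) applies. In both cases some finite \'etale cover has $q>0$.

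All finite \'etale covers have $q\leq d$, by \ref{geom}(2). Choose one, $Y'$, with $q$ maximal. Further \'etale covers have isogenous Albanese varieties, so the principle applies to the Albanese map of $Y'$. Hence $q(Y')=d$, and this map is birational. The class $\KK_{Y'}$ is then represented by an effective exceptional divisor. Being nef, this divisor is zero, and the Albanese map is an isomorphism.

\smallskip\noindent
{\bf Step 3}. {\em If $Y$ is of general type, it has a finite \'etale cover which is a compact Shimura variety.}

The class $\KK_Y$ is nef and big. By the principle, the exceptional locus of the contraction it defines is empty. So $\KK_Y$ is ample. Take a cover $M_0\times\cdots\times M_r$ as in \ref{geom}(4). We must show that $M_0$ is a point and that the other factors are arithmetic. Suppose not, and let $M$ be an offending factor.

Let $\Lambda$ be the commensurator of $\pi$ in $\Aut(\tilde Y)$. By uniqueness of the K\"ahler--Einstein metric on finite \'etale covers, $\Lambda$ acts by isometries. So it permutes the de Rham factors of $\tilde Y$, none of which is flat. Let $\Lambda'$ be the subgroup of finite index which preserves each of them.

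The image of $\Lambda'$ in $\Aut(\tilde M)$ commensurates $\pi_1(M)$, and contains a subgroup of finite index of it. This image is discrete, by \ref{geom}(4) or (5), and hence commensurable with $\pi_1(M)$. So $\tilde M/\Lambda'$ is a projective variety of positive dimension, and $\tilde Y$ carries a non-constant $\Lambda'$-invariant meromorphic function.

Some symmetric function of its finitely many $\Lambda$-translates is non-constant. This is a rational function $\varphi$ on $Y$ with $\pi_1^*\varphi=\pi_2^*\varphi$ on every \'etale self-correspondence of $Y$. It is therefore fixed by $\Gamma_1$, which contradicts (\ref{fixed}).
\end{proof}

For linear systems we obtain a dichotomy of the same shape as Ritt's.

\begin{cor}\label{ritt}
Let $\si,\tau$ be commuting linear polarized automorphisms of $L$, forming a primitive system. Then one of the following holds.
\begin{enumerate}
\item For some $(i,j)\neq(0,0)$, the automorphisms $\si^i$ and $\tau^j$ agree on $\C(X)$.
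\item They are both \'etale on some smooth variety $Y$. If the system is not bounded and has no exceptional set, one can take for $Y$ an abelian variety or a compact Shimura variety.
\end{enumerate}
\end{cor}

\begin{proof}
If the system has higher rank, Theorems \ref{etale} and \ref{class} give (2). Otherwise, by \ref{rems}(3), some $w\neq0$ fixes an element of $L\setminus\C$. The fixed field of $w$ is $A$-stable, so $L$ is algebraic over it. Every element of $L$ then has a finite orbit under $w$, and a non-zero multiple of $w$ fixes $\C(X)$ pointwise.
\end{proof}

\begin{para}{\bf Minimal difference equations}.
Let $(\Omega,\si)$ be a model of ACFA containing $\C$, with $\si$ the identity on $\C$. Let $a\in X(\Omega)$ be generic over $\C$, with $\si(a)\in K=\C(a)^{\rm alg}$, and assume that ${\rm tp}(a/\C)$ has SU-rank $1$. Then no $\si$-stable algebraically closed field lies strictly between $\C$ and $K$.

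Let $b$ be another realisation of this type, algebraic over $\C(a)$. By the description of types in \cite{CH}, there is a linear automorphism $\tau$ of $K$ which commutes with $\si$ and sends $a$ to $b$. If $\si$ and $\tau$ are polarized, they form a primitive system with $L=K$, and Corollary \ref{ritt} applies.

Assume that $\si$ stabilizes no function field, and that there is no exceptional set. There are then three possibilities. The relation between $a$ and $b$ may be explained by iteration, in the sense that $\tau^j(a)=\si^i(a)$ for some $j\neq0$. Or $a$ is interalgebraic with a point of a coset of a definable subgroup of an abelian variety. Or $a$ is interalgebraic with a generic point of a compact Shimura variety, on which the equation and the relation are both Hecke correspondences.
\end{para}

\end{document}
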